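\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}
\newtheorem*{mresult}{Main Result}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\GF}{\mathrm{GF}}
\newcommand{\MM}{\mathscr M}
\newcommand{\FF}{\mathscr F}
\newcommand{\GG}{\mathscr G}
\newcommand{\I}{\mathrm I}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\cl}{cl}

\title{The Optimal Exponent for Counting Near-Minimum Circuits\\ in Minor-Closed Classes of Binary Matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix any proper minor-closed class of binary matroids. We prove that a positively weighted member with $m$ elements has at most $m^{2\alpha+o(1)}$ circuits of weight at most $\alpha$ times its girth, for every fixed real $\alpha\ge1$. For large $m$, the bound $m^{3\alpha}$ holds for all $\alpha$ at once. Streit recently obtained the exponent $2\alpha$ for regular matroids and their 1- and 2-sums with bounded matroids, where it is already optimal. For arbitrary proper minor-closed classes, even a polynomial bound was an open question of Gurjar and Vishnoi. Our proof uses no decomposition theorem. We also obtain a randomized polynomial-time algorithm for the girth in every such class, which proves the randomized form of a conjecture of Geelen, Gerards, and Whittle.
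\end{abstract}

\section{Introduction}

Give the elements of a matroid positive weights $w$. Its \emph{girth} $g_w$ is the least weight of a circuit, and a circuit is \emph{$\alpha$-minimum} if it weighs at most $\alpha g_w$. Karger \cite{Kar93} and Subramanian \cite{Sub95} showed that cographic and graphic matroids have polynomially many such circuits for fixed $\alpha$. Gurjar and Vishnoi \cite{GV} proved the bound $m^{O(\alpha^2)}$ for regular matroids on $m$ elements. Chandrasekaran, Chekuri, and Zhu \cite{CCZ} lowered it to $m^{O(\alpha)}$, and Streit \cite{Str} to $(Km)^{2\alpha}$. Streit's bound also covers 1- and 2-sums of regular matroids and binary matroids of bounded size.

All three bounds rest on Seymour's decomposition theorem. Gurjar and Vishnoi asked whether the structure theory announced by Geelen, Gerards, and Whittle \cite{GGW} could give a polynomial bound in every proper minor-closed class. We show, without that theory, that excluding any one binary matroid as a minor already forces the exponent $2\alpha$.

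We count a family that includes the circuits. A \emph{cycle} of a matroid represented by a matrix is the support of a kernel vector. In the binary case, the cycles are the disjoint unions of circuits. For a class $\MM$, let $f_\MM(m,\alpha)$ be the largest number of nonempty cycles of weight at most $\alpha g_w$ in a positively weighted member of $\MM$ with at most $m$ elements.

\begin{mresult}
Let $\MM$ be a minor-closed class of binary matroids that does not contain every binary matroid.
\begin{enumerate}
\item For every fixed real $\alpha\ge1$, we have $f_\MM(m,\alpha)\le m^{2\alpha+o(1)}$.
\item There is $m_0=m_0(\MM)$ such that $f_\MM(m,\alpha)\le m^{3\alpha}$ for all $m\ge m_0$ and all $\alpha\ge1$.
\end{enumerate}
\end{mresult}

The one excluded class must be excluded, since binary matroids can have exponentially many minimum circuits \cite{ABV}. The lower bounds for graphs in \cite[Sections 1 and 4]{Str} show that the exponent in part~1 is optimal.

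\begin{corollary}
If $\MM$ is as above and contains the graphic matroids, then
\[
\lim_{m\to\infty}\frac{\log f_\MM(m,\alpha)}{\log m}=2\alpha
\]
for every $\alpha\in\frac12\mathbb Z$ with $\alpha\ge1$. Under the Erd\H{o}s girth conjecture, this holds for every real $\alpha\ge1$.
\end{corollary}

Our $o(1)$ depends on $\MM$ and $\alpha$ and is not explicit. We do not prove the bound $(K_\MM m)^{2\alpha}$, so for circuits of regular matroids the lower-order factor in \cite{Str} remains better.

\paragraph{Implications.}
In coding terms, a binary linear code of length $m$ and distance $d$ from any proper class closed under puncturing and shortening has at most $m^{2\alpha+o(1)}$ words of weight at most $\alpha d$. This was known for regular codes \cite{Str}.

The first stage of our proof works over every finite field. Let $q$ be a power of a prime $p$. Call a minor-closed class of $\GF(q)$-representable matroids \emph{proper} if it omits some $\GF(p)$-representable matroid.

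\begin{theorem}\label{thm:linear}
For every proper class $\MM$ over $\GF(q)$ there is $K$ such that $f_\MM(m,\alpha)\le m^{K\alpha}$ for all $m\ge2$ and $\alpha\ge1$.
\end{theorem}

Geelen, Gerards, and Whittle \cite{GGW} conjectured that the girth can be computed in polynomial time in every proper minor-closed class of binary matroids. It is asked in \cite{CCZ} whether random deletion achieves this. It does.

\begin{theorem}\label{thm:alg}
Fix a proper class $\MM$ over $\GF(q)$. Given a matrix representing an unweighted member of $\MM$, a randomized algorithm lists all $\alpha$-minimum circuits in time $m^{O(\alpha)}$ with high probability. In particular, it finds the girth in polynomial time.
\end{theorem}

By Khanna, Putterman, and Song \cite{KPS}, a basis of a binary matroid can be found in $O(\log m)$ rounds whenever all its restrictions have $m^{O(\alpha)}$ many $\alpha$-minimum circuits. Theorem~\ref{thm:linear} therefore gives the following.

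\begin{corollary}
In every proper minor-closed class of binary matroids, a basis can be found with high probability in $O(\log m)$ rounds of polynomially many independence queries.
\end{corollary}

\paragraph{Overview.}
Section~\ref{sec:linear} shows that light sets have small nullity, and deduces that light cycles have bounded VC dimension. This already gives a polynomial bound for fixed $\alpha$. Repeated random deletion then makes the exponent linear in $\alpha$, with a constant depending on the class.

Section~\ref{sec:sharp} brings that constant down to $2$. We pass to a limit in which a random light cycle has an additive entropy. There we recover a graph: we define vertices, and show that a set with three or more ends must fall apart, since otherwise it would generate a minor of cubic density (Lemma~\ref{lem:pair}). A minimal counterexample to the desired entropy inequality turns out to be a cycle of this graph. Each of its edges is handled by induction, and the cycle itself by an entropy form of the Moore bound. Section~\ref{sec:alg} gives the algorithm.

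\paragraph{Related Work.}
Geelen and Kapadia \cite{GK} gave randomized algorithms for the girth and cogirth of low-rank perturbations of graphic matroids. The cogirth case was derandomized in \cite{CXZ}, and \cite{CCZ} remarks that random deletion handles perturbations of regular matroids.

We borrow several ideas. Davies, Hatzel, Knauer, McCarty, and Ueckerdt \cite{DHK} read growth rates as shatter functions in order to find two close fundamental circuits. Lemma~\ref{lem:nullity} is a weighted variant of their argument, and Lemma~\ref{lem:vc} uses Assouad's duality \cite{Ass}. Raising the girth by deletion appears in \cite{KPS}, and deducing counts from deletion in \cite{Kar93,CCZ}. For the latter we use an inequality of Samorodnitsky \cite{Sam}. Our limit is Hrushovski's \cite{Hru}. That a set lighter than half the girth is determined by its boundary is the starting point of \cite{Sub95,GV,Str}. Claim~\ref{cl:split} uses dependent random choice \cite{FS}, and Claim~\ref{cl:moore} adapts the random-walk proofs of the Moore bound \cite{AHL,BR}.

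\section{Preliminaries}

Throughout, $\MM$ is a proper class over $\GF(q)$, and constants may depend on it. We write $\nu(S)$ for the nullity of a set $S$, so $S$ contains at most $q^{\nu(S)}$ cycles. Symmetric difference is written $+$.

The Growth Rate Theorem \cite{GKW} says that the simple members of a minor-closed class have size at most quadratic in their rank, unless the class contains all simple rank-2 matroids or all $\GF(q')$-representable matroids for some $q'$. The first exception cannot occur over $\GF(q)$. The second would force $q'$ to be a power of $p$, so it cannot occur in a proper class. The duals of the members of $\MM$ also form a proper class. Hence we have the following.

\begin{proposition}\label{prop:growth}
There is $K_0$ such that a rank-$r$ matrix over $\GF(q)$ representing a member of $\MM$, or the dual of one, has at most $K_0(r+1)^2$ distinct columns.
\end{proposition}

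We use two facts about set systems of VC dimension $d$ \cite{Sau,VC}. They have at most $(n+1)^d$ traces on any $n$ points. Also, for every $\eps>0$, a sample of at least $n_0(d,\eps)$ independent points estimates the probabilities of all the sets within $\eps$, with probability at least $1-\eps$. By the first fact, Boolean combinations of boundedly many of the sets again have bounded VC dimension.

\paragraph{Coarse dimension.}
The following formalism is due to Hrushovski \cite{Hru}; a self-contained account is in \cite[Section 2.1]{BB}. Take a nonprincipal ultraproduct of a sequence of structures in a countable language, and an infinite nonstandard integer $m$. The dimension of a definable set $D$ is the standard part of $\log|D|/\log m$. For a finite tuple $a$ and a countable set $Z$, let $\delta(a/Z)$ be the infimum of the dimensions of the $Z$-definable sets containing $a$. Juxtaposition denotes union.

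\begin{proposition}[\cite{Hru,BB}]\label{prop:dim}
After adding countably many symbols to the language, the following hold.
\begin{enumerate}
\item $\delta(a/Z)$ depends only on the type of $aZ$, and $\delta(ab/Z)=\delta(b/Z)+\delta(a/bZ)$.
\item Every nonempty $Z$-definable set has an element $a$ with $\delta(a/Z)$ equal to its dimension.
\item For countable $Z'\supseteq Z$, some $a'$ with the type of $a$ over $Z$ has $\delta(a'/Z')=\delta(a/Z)$.
\end{enumerate}
\end{proposition}

All our tuples have finite dimension, so $\delta$ obeys Shannon's inequalities. Put $\I(a;b/Z)=\delta(a/Z)-\delta(a/bZ)$. When this vanishes, we write $a\perp_Zb$ and call $a,b$ \emph{independent} over $Z$. Put $\cl(Z)=\{a:\delta(a/Z)=0\}$. Adding countably many members of $\cl(Z)$ to $Z$ changes no dimension, and
\begin{equation}\label{eq:cl}
a\perp_Zb\quad\Longrightarrow\quad\cl(aZ)\cap\cl(bZ)=\cl(Z).
\end{equation}

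A \emph{fresh copy} of $a$ over $Z$ is a tuple $a'$ as in part 3, where $Z'$ contains everything chosen so far. By $\aleph_1$-saturation, any further tuple can be copied along with $a$. Thus all notions defined below are preserved by copying. If $x_1,\dots,x_n$ are successive fresh copies over sets $Z_1,\dots,Z_n$ fixed beforehand, then additivity shows that each $x_i$ is independent over $Z_i$ from all the other objects together.

Finally, let $b_1,\dots,b_j$ be mutually independent over $Z$. For every $N$ they extend to an \emph{array}: mutually independent tuples $b_{i,x}$ for $x\in[N]$, with $b_{i,1}=b_i$, such that every $(b_{1,x_1},\dots,b_{j,x_j})$ has the type of $(b_1,\dots,b_j)$ over $Z$. To build it, take for each $i$ in turn $N-1$ fresh copies of $b_i$ over $Z$ and all tuples with a different first index.

\section{Counting with a Linear Exponent}\label{sec:linear}

Fix a represented matroid $M\in\MM$ with at most $m$ elements, where $m\ge2$, and positive weights $w$.

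\begin{lemma}\label{lem:nullity}
If $g_w\ge2$, $\beta\ge1$, and $w(F)\le\beta$, then $\nu(F)=O(\beta^3)$.
\end{lemma}
\begin{proof}
Let $k=\nu(F)$, and assume $k\ge4\beta$. Write the columns of $F$ in terms of a basis $B$ of $F$, so that the rows are indexed by $B$. At least $k/2$ elements of $F\setminus B$ weigh at most $1/2$. Any two of them form a cycle together with the rows in which they differ, so those rows have total weight at least $1$.

Sample $s=\lceil2\beta\ln k\rceil$ rows independently in proportion to weight. A given pair agrees on the sample with probability at most $e^{-s/\beta}\le k^{-2}$, so some sample distinguishes all pairs. Contracting the rest of $B$ in $M|F$ leaves $k/2$ distinct columns in rank at most $s$. Thus $k/2\le K_0(2\beta\ln k+2)^2$, which gives the lemma.
\end{proof}

\begin{lemma}\label{lem:vc}
If $g_w\ge2$, then the cycles of weight at most $\beta$ have VC dimension bounded in terms of $\beta$ and $\MM$.
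\end{lemma}
\begin{proof}
Suppose they shatter a set of $2^j$ elements. Then some $j$ of them give these elements distinct membership patterns. The union $F$ of these $j$ cycles contains $2^j-1$ of the elements. A matrix whose rows are a basis of the kernel vectors supported in $F$ represents $(M|F)^*$, and equal columns belong to the same cycles of $M|F$. Hence
\[
2^j-1\le K_0(\nu(F)+1)^2=O\big((j\beta)^6\big),
\]
which bounds $j$.
\end{proof}

Let each element $e$ die independently at exponential rate $w(e)$, and let $S_t$ be the set alive at time $t$.

\begin{lemma}\label{lem:delete}
There is $K_1\ge1$ such that $\E\,\nu(S_t)\le1/m$ whenever $t\ge K_1\ln m/g_w$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:vc} and rescaling, there is a constant $d$ such that every restriction of $M$ has at most $m^d$ circuits of weight at most twice its own girth. Run the process in stages. A stage that starts with girth $h$ lasts for time $(d+3)\ln m/h$. It \emph{succeeds} if it destroys all circuits of weight at most $2h$, and it fails with probability at most $m^{-3}$.

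Each successful stage deletes an element and at least doubles the girth. So, with probability at least $1-m^{-2}$, we reach an independent set after at most $m$ stages of total length at most $2(d+3)\ln m/g_w$. In the remaining case the nullity is at most $m$.
\end{proof}

For $q=2$ and unit weights, the next lemma is due to Samorodnitsky \cite{Sam}. We include a proof of the form we need.

\begin{lemma}\label{lem:sam}
Let $c_q=q\ln q/(q-1)$. Summing over all cycles, including the empty one,
\[
\sum_Ce^{-c_qt\,w(C)}\le\E\,q^{\nu(S_{c_qt})}\le q^{\E\nu(S_t)}.
\]
\end{lemma}
\begin{proof}
The sum is the expected number of cycles in $S_{c_qt}$, which gives the first inequality. For the second, fix $e$ and put $\lambda=e^{-tw(e)}$ and $\theta=\lambda^{c_q}$. The power series of $q^\lambda-1$ has nonnegative coefficients, so $\ln(q^\lambda-1)$ is convex in $\ln\lambda$. Its tangent at $\lambda=1$ gives $1+(q-1)\theta\le q^\lambda$. By convexity in $x_1-x_0$,
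\[
\log_q\big((1-\theta)q^{x_0}+\theta q^{x_1}\big)\le(1-\lambda)x_0+\lambda x_1\qquad\text{if }0\le x_1-x_0\le1.
\]
Take $x_0$ and $x_1$ to be $\log_q\E\,q^{\nu(S_{c_qt})}$ conditioned on $e$ being dead and alive, respectively. Induction on the ground set now proves the second inequality for every set function $\nu$ whose increments lie in $[0,1]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Take $t=K_1\ln m/g_w$ in the last two lemmas. There are at most $q\,m^{c_qK_1\alpha}$ cycles of weight at most $\alpha g_w$.
\end{proof}

\section{Counting with the Optimal Exponent}\label{sec:sharp}

Now let $q=2$. Suppose part 1 of the main result fails, so that $f_\MM(m,\alpha)\ge m^\gamma$ for some $\gamma>2\alpha$ and infinitely many $m$. Fix $\beta>2\alpha$ and an integer $J\ge3$ with
\begin{equation}\label{eq:gamma}
(1+3/J)(\beta+J^{-2})<\gamma.
\end{equation}

\subsection{Marking Cycles and Passing to a Limit}

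We first sample twice, as in cut sparsification \cite{Kar99}. The first sample makes light sets small. The second leaves boundedly many marks on each cycle.

\begin{lemma}\label{lem:prep}
There is a constant $R$ with the following property. For all large $m$, there are a matroid $M\in\MM$ on a set $E$ of at most $m$ elements, weights $w$, a function $\omega_0:E\to R^{-1}\mathbb Z_{\ge0}$, a coloring of $E$ with $O(1)$ colors, and a family $\FF$ of at least $f_\MM(m,\alpha)/4$ cycles of weight at most $\beta$, such that:
\begin{enumerate}
\item $g_w\ge2$, and $w(e)=\Omega(1/\log m)$ for all $e$.
\item $|\omega_0(S)-w(S)|\le J^{-2}$ for every $S=(X\cap C_0)\setminus(C_1\cup\dots\cup C_J)$, where $X\in\FF$ and the $C_i$ are possibly empty cycles of weight at most $2J\beta+1$.
\item In each $X\in\FF$, the elements with $\omega_0>0$ have distinct colors.
\end{enumerate}
\end{lemma}
\begin{proof}
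Take an extremal weighted matroid, scaled to have girth $2$, and fix $\rho>1$ with $2\alpha\rho<\beta$. Let $\ell=K_2\ln m$. Replace each $w(e)$ independently by $\ell^{-1}\mathrm{Poisson}(\rho\ell w(e))$. A circuit of old weight $x\ge2$ gets new weight below $2$ with probability at most $e^{-c\ell x}$, where $c=c(\rho)>0$. If $K_2$ is large, Theorem~\ref{thm:linear} shows that with probability $1-o(1)$ this happens to no circuit. Each cycle of old weight at most $2\alpha$ gets new weight at most $\beta$ with probability $1-o(1)$. Fix an outcome with girth at least $2$ in which at least half of them do. The elements of new weight zero form an independent set, so contracting them keeps distinct cycles distinct. This gives part 1.

Next let $\omega_0(e)=R^{-1}\mathrm{Poisson}(Rw(e))$ independently. For a fixed cycle $X$, this samples $\mathrm{Poisson}(Rw(X))$ independent points of $X$ in proportion to $w$. The sets in part 2 have bounded VC dimension by Lemma~\ref{lem:vc}. So, for a large constant $R$, the cycle $X$ satisfies part 2 with probability at least $3/4$. It then has at most $R(\beta+1)$ elements with $\omega_0>0$, and a random coloring with enough colors gives part 3 with probability at least $3/4$. Some outcome therefore retains half of the remaining cycles.
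\end{proof}

Put $\omega=(1+3/J)\omega_0$, and call $e$ a \emph{mark} if $\omega(e)>0$. The \emph{syndrome} $\sigma Y$ of a set $Y$ is the sum of its columns. Take an ultraproduct of these structures along our sequence of values of $m$. It has sorts for elements, subsets, vectors, and reals, and symbols for $\in,\sigma,w,\omega,\FF$ and the colors. The set $\FF$ has dimension at least $\gamma$, and every element $e$ has $\delta(e)\le1$.

A set is \emph{tame} if it lies in the Boolean ring generated by the cycles and singletons on which $w+\omega$ is finite. A tame set is \emph{null} if $w+\omega$ is infinitesimal on it. Tame sets have finite dimension, finitely many marks, and $O(\log m)$ elements. We record two facts.
\begin{itemize}
\item[(a)] A tame subset of a tame set $F$ lies in $\cl(F)$. Indeed, singletons and cycles of bounded weight have only $(\log m)^{O(1)}$ traces on $F$, by Lemma~\ref{lem:vc}.
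\item[(b)] A set $Y$ with $w(Y)<1$ is definable from $\sigma Y$, because $g_w\ge2$.
\end{itemize}

A \emph{piece} is a tame set modulo null sets. It has a well-defined set of marks, and real weights $w$ and $\omega$. Its syndrome lies in the vector space
\[
V=\{\sigma Y:Y\text{ tame}\}\,/\,\{\sigma Q:Q\text{ null}\}.
\]
Pieces and members of $V$ enter tuples through chosen representatives. Let $V(Z)$ be the subspace of classes with a representative in $\cl(Z)$. A piece is \emph{$Z$-local} if it has a representative in $\cl(Z)$. Its syndrome then lies in $V(Z)$, and its marks lie in $\cl(Z)$.

\begin{lemma}\label{lem:local}
\leavevmode
\begin{enumerate}
\item Subpieces of $Z$-local pieces are $Z$-local. Every piece $F$ has a largest $Z$-local subpiece $F_Z$.
\item If $w(A)<1$ and $\sigma A\in V(Z)$, then $A$ is $Z$-local.
\item If $a\perp_Zb$, then $V(aZ)\cap V(bZ)=V(Z)$, and a piece that is both $aZ$-local and $bZ$-local is $Z$-local.
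\end{enumerate}
\end{lemma}
\begin{proof}
The first assertion is (a). For the second, represent $F$ by $Y$. Choose tame subsets $Y_1\subseteq Y_2\subseteq\cdots$ of $Y$ in $\cl(Z)$ on which $w+\omega$ tends to its supremum over such subsets. Let $Y'$ be a fresh copy of $Y$ over $Z$ and all the $Y_i$. Then $Y\cap Y'$ contains every $Y_i$, and it lies in $\cl(Z)$ by (a) and \eqref{eq:cl}. So it represents $F_Z$.

For part 2, adjust a representative of $A$ by a null set so that its syndrome lies in $\cl(Z)$, and apply (b).

For pieces, part 3 follows by intersecting the two representatives. For vectors, suppose $u\in\cl(aZ)$ and $v\in\cl(bZ)$ satisfy $u+v=\sigma Q$ with $Q$ null. Extend $u,v$ to an array $u_x,v_y$ over $Z$, with $x,y\in\{1,2\}$. Let $Q_{xy}$ be the null set with syndrome $u_x+v_y$. The sum of these four sets is a null cycle, hence empty. So
\[
Q=(Q\cap Q_{12})+(Q\cap Q_{21})+(Q\cap Q_{22}).
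\]
By (a), (b), and \eqref{eq:cl}, the three terms lie in $\cl(uZ)$, $\cl(vZ)$, and $\cl(Z)$, respectively. Hence $u+\sigma(Q\cap Q_{12})\in\cl(uZ)\cap\cl(vZ)=\cl(Z)$.
\end{proof}

\begin{definition}
A \emph{$Z$-ear} is a piece that is not $Z$-local and is minimal among the nonzero pieces with syndrome in $V(Z)$.
\end{definition}

In a graph, one should picture a path whose ends are known but whose route is not. By minimality, a $Z$-ear has no nonzero $Z$-local subpiece.

\begin{lemma}\label{lem:ear}
\leavevmode
\begin{enumerate}
\item If $\sigma Y\in V(Z)$, then $Y\setminus Y_Z$ is a disjoint union of finitely many $Z$-ears.
\item Let $A$ be a $Z$-ear with $A\perp_Zc$, and let $F$ be $cZ$-local. Then $A$ is disjoint from $F$. Every $D\subseteq A\cup F$ with $\sigma D\in V(cZ)$ contains $A$ or is disjoint from it.
\item If $A_i$ is a $Z_i$-ear for $i\in[n]$, then $\sigma A_1,\dots,\sigma A_n\in V$ represent a member of $\MM$.
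\item A $Z$-ear $A$ contained in a union of $J$ members of $\FF$ has $\omega(A)\ge1+1/J$.
\end{enumerate}
\end{lemma}
\begin{proof}
For part 1, every nonzero subpiece of $Y\setminus Y_Z$ with syndrome in $V(Z)$ has weight at least $1$, by Lemma~\ref{lem:local}.2. Partition $Y\setminus Y_Z$ into as many such subpieces as possible. For part 2, Lemma~\ref{lem:local}.3 shows that $A\cap F$ is $Z$-local, hence zero, and that $\sigma(D\cap A)=\sigma D+\sigma(D\cap F)$ lies in $V(Z)$.

For part 3, add to $Z_i$ a representative of $\sigma A_i$ in $\cl(Z_i)$, and replace the $A_i$ by successive fresh copies over the $Z_i$. This preserves their syndromes. Call $\Lambda\subseteq[n]$ a \emph{relation} if $\sum_{i\in\Lambda}\sigma A_i=0$. By part 2 the $A_i$ are now disjoint, and the subpieces of their union with zero syndrome are the pieces $\bigcup_{i\in\Lambda}A_i$ for relations $\Lambda$.

Choose disjoint representatives of the $A_i$. Choose a null set $Q$ such that $F=Q\cup\bigcup_iA_i$ contains a cycle representing $\bigcup_{i\in\Lambda}A_i$ for every relation $\Lambda$. By Lemma~\ref{lem:nullity}, $F$ contains finitely many cycles. Each differs from one of these unions by a null set. Pick $e_i\in A_i$ outside all those null sets, and contract everything else in $M|F$. The cycles of the resulting minor are exactly the relations. By \L o\'s's theorem, this finite matroid lies in $\MM$.

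For part 4, let $A\subseteq X_1\cup\dots\cup X_J$. Represent $A$ by a set whose syndrome lies in $\cl(Z)$, and let $A'$ be a fresh copy over $Z$ and that syndrome. Then $C=A+A'$ is a cycle of weight at most $2J\beta+1$. By part 2, it meets $\bigcup_lX_l$ in the piece $A$. In particular $C$ is nonempty, so $w(A)\ge1$. Now $A$ is the disjoint union of the $J$ pieces $(X_l\cap C)\setminus(X_1\cup\dots\cup X_{l-1})$. Lemma~\ref{lem:prep}.2 gives $\omega(A)\ge(1+3/J)(1-1/J)\ge1+1/J$.
\end{proof}

\subsection{Recovering a Graph}

From now on we work over a countable \emph{base} of parameters, which we omit from the notation. Thus $V(a)$, $\delta(a)$, and $a\perp b$ are taken over the base, and an \emph{ear} is an ear over the base. Put $V_0=V(\varnothing)$, and write $\equiv$ for congruence modulo $V_0$.

A \emph{free extension} adds to the base a tuple independent of all objects chosen so far. It preserves their dimensions. By Lemma~\ref{lem:local}.3, it also does not change which of their subpieces are local over them, or which of their syndromes lie in the spaces $V(\cdot)$ they generate. So ears remain ears.

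\begin{definition}
A vector $v\in V\setminus V_0$ is a \emph{vertex} if there are tuples $a\perp b$ with $v\in V(a)$, a vector $k\in V(b)\setminus V_0$, and an $ab$-ear $L$ with $\sigma L=v+k$. We call $L$ a \emph{leg} of $v$. A \emph{wire} is a piece $A$ with $\sigma A\equiv u+v$, where each of the \emph{ends} $u,v$ is a vertex or $0$. If $\sigma A\equiv0$, we take both ends to be $0$.
\end{definition}

Being a vertex depends only on the class of $v$ modulo $V_0$. It survives free extensions, since the witnesses can be replaced by a fresh copy over $v$.

We will twice \emph{attach legs} to a piece $A$ with $\sigma A\equiv v_1+\dots+v_j$, where the $v_i$ are vertices. Choose witnesses $a_i,b_i,k_i,L_i$, with representatives of $v_i$ and $k_i$ among the entries of $a_i$ and $b_i$. Let $c$ consist of $A$, its marks, and the $a_i$. Replace each $(b_i,L_i)$ in turn by a fresh copy over $a_i$, and put $b=b_1\cdots b_j$. Then $c,b_1,\dots,b_j$ are mutually independent, so the $k_i$ are linearly independent modulo $V(c)$. Also, $L_i$ is independent over $a_ib_i$ from $c$, $b$, and the other legs together. By Lemma~\ref{lem:ear}.2, the union $F=A\cup L_1\cup\dots\cup L_j$ is disjoint, so $\sigma F\in V(b)$. By the same lemma, every subpiece of $F$ with syndrome in $V(cb)$ has the form
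\begin{equation}\label{eq:legs}
D\cup\bigcup_{i\in\Lambda}L_i,\qquad D\subseteq A,\quad\Lambda\subseteq[j].
\end{equation}

\begin{lemma}\label{lem:pair}
If $\sigma A\equiv v_1+\dots+v_j$ for vertices $v_i$, then $A$ is a finite disjoint union of wires whose nonzero ends are among the $v_i$. Moreover, pairwise incongruent vertices are linearly independent modulo $V_0$.
\end{lemma}
\begin{proof}
We show that if $j\ge3$, then $\sigma D\equiv\sum_{i\in\Lambda}v_i$ for some $D\subseteq A$ and some nonempty proper subset $\Lambda$ of $[j]$. The first assertion then follows by induction on $j$. The second follows by applying this to $A=0$ and a minimal dependence.

Attach legs, and decompose $F$ over $b$ by Lemma~\ref{lem:ear}.1. Each part has the form \eqref{eq:legs}. The part containing $L_1$ is not $b$-local, so it is a $b$-ear. For this part,
\[
\sigma D+\sum_{i\in\Lambda}v_i\in V(c)\cap V(b)=V_0.
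\]
It remains to rule out $\Lambda=[j]$. In that case, after absorbing a vector of $V_0$ into $k_1$ and $b_1$, we have a $b$-ear with syndrome $k_1+\dots+k_j$. Extend $b_1,\dots,b_j$ to an array with $N$ copies of each. The corresponding vectors $k_{i,x}$ are linearly independent by Lemma~\ref{lem:local}.3. Every sum $k_{1,x_1}+\dots+k_{j,x_j}$ is the syndrome of an ear over $b_{1,x_1}\cdots b_{j,x_j}$. By Lemma~\ref{lem:ear}.3, some member of $\MM$ has $N^j\ge N^3$ distinct columns and rank at most $jN$. For large $N$, this contradicts Proposition~\ref{prop:growth}.
\end{proof}

Consequently, a partition of an ear into at least two nonzero wires can be read as a graph. Its nodes are $0$ and the vertices modulo $V_0$, and each wire is an edge joining its ends. A set of edges has syndrome in $V_0$ exactly when all its degrees are even. By minimality of the ear, \emph{the wires form a single cycle of this graph}.

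The next lemma produces vertices. It says that independent tuples can be separated by cutting only at vertices. The free extension plays the role of choosing a root in a graph.

\begin{lemma}\label{lem:cut}
Let $a\perp b$, and let $F$ be a piece. After a free extension, there is a piece $G$ with $F_a\subseteq G\subseteq F$ and $G\cap F_b\subseteq F_a$ that has the following property. For every $Y\subseteq F$ with $\sigma Y\in V(b)$, the vector $\sigma(Y\cap G)$ is congruent to a sum of vertices lying in $V(a)$.
\end{lemma}
\begin{proof}
Put $F^\circ=F\setminus(F_a\cup F_b)$. For a tuple $z\perp abF$, consider the binary vector space
\[
\GG_z=\{D\subseteq F^\circ:\sigma D\in V(az)+V(bz)\}.
\]
We first bound its dimension independently of $z$. Work over $z$, which does not change $F^\circ$, and let $D_1,\dots,D_n\in\GG_z$ be linearly independent. Enlarge $a$ and $b$ within their closures so that each $\sigma D_i$ is the sum of an entry of $a$ and an entry of $b$. Take an array $a_x,b_y$ with $x,y\in\{1,2\}$. Over each pair $a_xb_y$, take a fresh tuple $(F^{xy},(D_i^{xy})_i)$ of the type that $(F,(D_i)_i)$ has over $ab$. Then
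\[
F^{11}\perp_{a_1}F^{12},\qquad F^{11}\perp_{b_1}F^{21},\qquad F^{11}\perp F^{22}.
\]
By Lemma~\ref{lem:local}.3, $(F^{11})^\circ$ is disjoint from the other three copies of $F$. So the $n$ pieces $\sum_{x,y}D_i^{xy}$ are linearly independent. They have zero syndrome, so they are represented by cycles within a set of weight at most $4w(F)+1$. Lemma~\ref{lem:nullity} now bounds $n$.

Choose $z$ maximizing $|\GG_z|$, replace it by a fresh copy over $abF$, and add it to the base. Write $\GG$ for the resulting finite space. Over the new base,
\begin{equation}\label{eq:max}
\GG_{z'}=\GG\qquad\text{for every }z'\perp abF.
\end{equation}
Since $V(a)\cap V(b)=V_0$, the syndrome of $D\in\GG$ has well-defined components $\pi_a(D)\in V(a)/V_0$ and $\pi_b(D)\in V(b)/V_0$. Every member of $\GG$ is a disjoint union of minimal nonzero members. Call a minimal member $D$ \emph{crossing} if $\pi_b(D)\ne0$.

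\begin{claim}\label{cl:vertex}
If $D$ is crossing, then $\pi_a(D)$ is zero or a vertex.
\end{claim}
\begin{proof}[Proof of Claim]
Write $\sigma D=u+k$ with $u\in V(a)$ and $k\in V(b)\setminus V_0$, and add representatives of $u$ and $k$ to $a$ and $b$. Let $(a',F',D')$ be a fresh copy of $(a,F,D)$ over $b$, so that $\sigma D'=u'+k$. Then $a'\perp abF$ and $a\perp a'bF'$. The piece $D\cap D'$ is $b$-local, hence zero. It suffices to show that $D\cup D'$, whose syndrome is $u+u'$, is an $aa'$-ear.

Suppose $B\subseteq D$ and $B'\subseteq D'$ satisfy $\sigma B+\sigma B'\in V(aa')$. Then $\sigma B'\in V(F'a'b)\cap V(Faa'b)=V(a'b)$. Hence $B\in\GG_{a'}=\GG$ by \eqref{eq:max}, and so $B\in\{0,D\}$. Symmetrically, $B'\in\{0,D'\}$. If exactly one of $B,B'$ were zero, then $k\in V(aa')\cap V(b)=V_0$, which is false. So $D\cup D'$ is minimal. It is not $aa'$-local, because we have just seen that $\sigma D\notin V(aa')$.
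\end{proof}

Next, a minimal member $D$ that is not crossing but meets a crossing member is the sum of two crossing members. To see this, choose a crossing $D'$ that meets $D$, with $D'\setminus D$ minimal. Since $\pi_b(D+D')\ne0$, the piece $D+D'$ contains a crossing $D''$. This $D''$ meets $D$, as otherwise it would be a proper subpiece of $D'$. So $D''\setminus D=D'\setminus D$. Then $D'+D''$ is a nonzero member of $\GG$ inside $D$, and it equals $D$.

Let $S$ be the union of the crossing members, and put $G=F_a\cup(F^\circ\setminus S)$. We have shown that every minimal member is either a sum of crossing members, and so lies in $S$, or is disjoint from $S$ and has $\pi_b=0$. Now let $Y\subseteq F$ have $\sigma Y\in V(b)$. Then $Y\cap F^\circ\in\GG$. Hence $Y\cap S$ is a sum of crossing members, and $\sigma(Y\cap G)\in V(a)$. The rest of $Y$ is $b$-local, so $\sigma(Y\cap G)+\sigma(Y\cap S)\in V(b)$. Thus $\sigma(Y\cap G)$ has class $\pi_a(Y\cap S)$, and Claim~\ref{cl:vertex} finishes the proof.
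\end{proof}

\begin{lemma}\label{lem:shrink}
Let $e$ be a mark of a wire $A$. After a free extension, $e$ lies in a wire $A'\subseteq A$ with both ends in $V(e)$.
\end{lemma}
\begin{proof}
Attach legs at the nonzero ends of $A$ to obtain $F$, $b$, and $c$. Apply Lemma~\ref{lem:cut} with $a=e$ and $Y=F$. Then $G$ contains $e$, and $\sigma G$ is congruent to a sum of vertices in $V(e)$. So $G$ has the form \eqref{eq:legs} with $\sum_{i\in\Lambda}k_i\in V(c)$. This forces $\Lambda=\varnothing$, that is, $G\subseteq A$. Split $G$ into wires by Lemma~\ref{lem:pair}, and take the one containing $e$.
\end{proof}

\subsection{Combining Local Entropy Estimates}

For a finite set $T$ of marks, regarded as a tuple, put
\[
\Delta(T/Z)=\delta(T/Z)-\sum_{e\in T}\omega(e)\,\delta(e/Z).
\]

\begin{proposition}\label{prop:entropy}
Over any base, let $A$ be a piece contained in a member of $\FF$, with $\sigma A\in V_0$. Then its set $T$ of marks satisfies $\Delta(T)\le0$.
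\end{proposition}
\begin{proof}
Take a counterexample with the least number $n$ of marks, over all bases. In any counterexample with $n$ marks, all marks lie in one ear contained in $A$. Indeed, $\Delta$ is subadditive over the decomposition in Lemma~\ref{lem:ear}.1, it vanishes on the local part, and it is nonpositive on ears with fewer than $n$ marks. In particular, Lemma~\ref{lem:ear}.4 gives
\[
W:=\omega(T)\ge1+1/J.
\]

\begin{claim}\label{cl:split}
Over some base there is a counterexample $X$ with $n$ marks that is an ear and has a partition into wires, at least two of which contain marks.
\end{claim}
\begin{proof}[Proof of Claim]
Let $\Delta^*\in(0,n]$ be the supremum of $\Delta(T/c)$ over tuples $c$, and put $\eps=\Delta^*/(6J)$. Enlarge the base so that $\Delta(T)\ge\Delta^*-\eps$. For every tuple $c$,
\begin{equation}\label{eq:Delta}
\Delta(T/c)=\Delta(T)-\I(T;c)+\sum_{e\in T}\omega(e)\,\I(e;c),
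\end{equation}
and the left side is at most $\Delta(T)+\eps$. Hence some $e\in T$ satisfies
\begin{equation}\label{eq:contract}
\I(e;c)\le\frac{\I(T;c)+\eps}{1+1/J}.
\end{equation}
The same holds for every copy of $T$.

Put $T_1=T$ and fix $e_0\in T_1$. Given $T_l$, choose $e_l\in T_l$ satisfying \eqref{eq:contract} with $c=e_0$, and let $T_{l+1}$ be a fresh copy of $T_l$ over $e_l$. Then $\I(T_{l+1};e_0)=\I(e_l;e_0)$. The recurrence \eqref{eq:contract} has fixed point $J\eps$, so after finitely many steps we reach a mark $a=e_l$ with $\I(a;e_0)\le2J\eps$.

Take a fresh copy of this whole chain over $e_0$, and let $b$ be the copy of $a$. Then $a\perp_{e_0}b$, and so $\I(ab;e_0)\le4J\eps$. Let $z$ be a fresh copy of $e_0$ over $ab$. Then $a\perp_zb$. Every set $T'$ in either chain has $\I(T';z)\le\I(ab;z)\le4J\eps$, so \eqref{eq:Delta} gives
\[
\Delta(T'/z)\ge\Delta^*-\eps-4J\eps>0.
\]

Add $z$ to the base. Each $T'$ is now the set of marks of an ear that is a counterexample. Let $F$ be the union of these ears, and apply Lemma~\ref{lem:cut}. We have $a\in G$. Also $b\notin G$: otherwise $\{b\}$ would be $a$-local and $b$-local, hence local over the base, although it lies in an ear. Consecutive sets in the chain from $a$ to $b$ share a mark, so one of the ears $X$ has marks both inside and outside $G$. Both $\sigma(X\cap G)$ and $\sigma(X\setminus G)$ are congruent to sums of vertices. Lemma~\ref{lem:pair} gives the partition.
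\end{proof}

From now on $T$ denotes the marks of $X$. In a partition of $X$ into nonzero wires, call the wires containing marks \emph{blocks}.

\begin{claim}\label{cl:blocks}
After a free extension, there is such a partition with blocks $A_1,\dots,A_r$, where $r\ge2$, in which both ends of $A_i$ lie in $V(e)$ for every mark $e$ of $A_i$.
\end{claim}
\begin{proof}[Proof of Claim]
Choose the free extension and the partition to maximize $r$. If a wire lies inside $A_i$, then its complement in $A_i$ splits into wires by Lemma~\ref{lem:pair}. So, even after further free extensions, a wire inside $A_i$ contains all marks of $A_i$ or none.

Fix $i$, and let $A_i$ have $n_i$ marks. Apply Lemma~\ref{lem:shrink} repeatedly, running through these marks cyclically. This gives a decreasing sequence of wires, each containing all $n_i$ marks. Their weights are at most $\beta$. So after finitely many steps there are $2n_i+1$ consecutive terms across which $w$ drops by less than $1$. Let $A^*$ be the middle one.

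For each mark $e$ of $A_i$, these terms include wires $A^-\supseteq A^*\supseteq A^+$ such that the ends of $A^-$ and $A^+$ lie in $V(e)$. By Lemma~\ref{lem:local}.2, $A^-\setminus A^+$ is $e$-local. Partition $X$ into $A^*$, wires inside $A^-\setminus A^*$, and wires outside $A^-$. In the resulting graph cycle, the edges inside $A^-$ have odd degree only at the two ends of $A^-$, so they form a path. Each end of $A^*$ is therefore joined to an end of $A^-$ by $e$-local wires, and so it lies in $V(e)$. Replace $A_i$ by $A^*$, and split $A_i\setminus A^*$ into wires. Do this for each $i$.
\end{proof}

Number the blocks in their order around the cycle. Let $T_i$ now be the marks of $A_i$, and put $W_i=\omega(T_i)$. Fix a new $\eps>0$. Among the tuples $s$ with both ends of $A_i$ in $V(s)$, choose $s_i$ with $\I(s_i;T)$ within $\eps$ of the infimum. We may assume that $s_i$ lists representatives of the two ends. By taking fresh copies over $T$ and representatives of the ends in $\cl(T)$, we may also assume that $s_1,\dots,s_r$ are mutually independent over $T$. For $S\subseteq[r]$, put
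\[
\kappa_i=\delta(s_i/T),\qquad h(S)=\I\big((s_i)_{i\in S};T\big)=\delta\big((s_i)_{i\in S}\big)-\sum_{i\in S}\kappa_i.
\]
The function $h$ is nonnegative, monotone, and submodular.

Let $e\in T_i$, and take a fresh copy $s'$ of $s_i$ over $e$ and representatives of the ends in $\cl(e)$. Then $s'$ competes in the infimum, and $\I(s';T)=\I(s_i;e)$. Hence
\begin{equation}\label{eq:common}
\I(s_i;e)\ge h(i)-\eps,\qquad\text{or equivalently}\qquad\delta(s_i/e)\le\kappa_i+\eps.
\end{equation}
We have $\delta(T)\le h([r])+\sum_i\delta(T_i/s_i)$. Since $\sigma A_i\in V(s_i)$ and $|T_i|<n$, minimality gives $\Delta(T_i/s_i)\le0$. With \eqref{eq:common}, this yields
\begin{equation}\label{eq:reduce}
\Delta(T)\le h([r])-\sum_iW_ih(i)+W\eps.
\end{equation}

\begin{claim}\label{cl:moore}
$h([r])\le\sum_iW_ih(i)+Wr\eps$.
\end{claim}
\begin{proof}[Proof of Claim]
Parts 1 and 4 of Lemma~\ref{lem:ear} give the following rule.
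\begin{itemize}
\item[$(*)$] If $P$ lies in a union of $J$ members of $\FF$, $\omega(P)\le1$, and $\sigma P\in V(Z)$, then $P$ is $Z$-local.
\end{itemize}
Apply this to the arc strictly between blocks $i$ and $j$, with $Z=s_is_j$. We allow $i=j$, in which case the arc is $X\setminus A_i$. If the arc has $\omega\le1$, then \eqref{eq:common} shows that adding its blocks to any set containing $i$ and $j$ raises $h$ by at most $r\eps$. In particular, if $W-W_i\le1/J$ for some $i$, then $h([r])\le h(i)+r\eps$ and $W_i\ge1$, and we are done. So assume $W-W_i>1/J$ for all $i$.

Tile the real line by consecutive half-open intervals indexed by $t\in\mathbb Z$, where interval $t$ has length $W_t$. Indices of blocks are read modulo $r$. Let $S[x,y]\subseteq[r]$ be the set of blocks whose intervals meet $[x,y]$, and put
\[
\phi(\tau)=\frac1W\int_0^Wh(S[x,x+\tau])\,dx.
\]
Then $\phi$ is continuous, and $W\phi(0)=\sum_iW_ih(i)$. Submodularity and monotonicity, applied to $[x,x+\tau]$ and $[x+\eta,x+\tau+\eta]$, give $2\phi(\tau)\ge\phi(\tau+\eta)+\phi(\tau-\eta)$ for $0\le\eta\le\tau$. So $\phi$ is concave. The blocks outside $S[x,x+W-1]$ are consecutive and have total $\omega$ at most $1$. Therefore
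\begin{equation}\label{eq:close}
h([r])\le\phi(W-1)+r\eps.
\end{equation}

To bound the initial slope of $\phi$, we build a walk of length $1$ from $J$ copies of $X$. Fix $x$. For $0\le l\le J$, let $t_l\in\mathbb Z$ index the interval containing $x+l/J$. Our assumption gives $t_l-t_{l-1}<r$. Put $S_l=S[x+(l-1)/J,x+l/J]$. Let $X^1$ be $X$, together with its wires, the tuples $s_i$, and a member of $\FF$ containing it. Let $X^{l+1}$ be a fresh copy of $X^l$ over the tuple $s_{t_l}$ of $X^l$. For $t_{l-1}\le t\le t_l$, let $s_t^*$ be the tuple $s_t$ of $X^l$. This is consistent where the ranges overlap. By independence,
\begin{equation}\label{eq:walk}
\delta(s^*_{t_0}\cdots s^*_{t_J})-\sum_{t=t_0}^{t_J}\kappa_t=\sum_{l=1}^Jh(S_l)-\sum_{l=1}^{J-1}h(t_l).
\end{equation}

Let $P$ be the sum of the wires strictly between block $t_0$ and block $t_J$, where those after block $t_{l-1}$ and up to block $t_l$ are taken from $X^l$. The ends of block $t_l$ agree in $X^l$ and $X^{l+1}$. So the syndromes telescope, and $\sigma P\in V(s^*_{t_0}s^*_{t_J})$. The blocks used have total $\omega$ at most $1<W$, so their indices are distinct modulo $r$. Their marks thus have distinct colors, and none cancels in $P$. By $(*)$, all these marks lie in $\cl(s^*_{t_0}s^*_{t_J})$. Now \eqref{eq:common} bounds the left side of \eqref{eq:walk} by $h(t_0)+h(t_J)+r\eps$. Averaging over $x$ gives
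\[
J\big(\phi(1/J)-\phi(0)\big)\le\phi(0)+r\eps.
\]
Since $W-1\ge1/J$, concavity yields $\phi(W-1)\le\phi(0)+(W-1)(\phi(0)+r\eps)$. Combining this with \eqref{eq:close} proves the claim.
\end{proof}

By \eqref{eq:reduce} and Claim~\ref{cl:moore}, $\Delta(T)\le W(r+1)\eps$ for every $\eps>0$. This contradicts $\Delta(T)>0$.
\end{proof}

\begin{proof}[Proof of Main Result]
Work over the empty base. Choose $X\in\FF$ with $\delta(X)\ge\gamma$, and let $T$ be its marks. A $T$-ear inside $X$ would contain a mark by Lemma~\ref{lem:ear}.4, but these marks are $T$-local. So there is no such ear, and $X$ is $T$-local by Lemma~\ref{lem:ear}.1. Write $X=Y+Q$ with $Y\in\cl(T)$ and $Q$ null. Since $\sigma Q=\sigma Y$, fact (b) gives $X\in\cl(T)$. By Proposition~\ref{prop:entropy} and Lemma~\ref{lem:prep}.2,
\[
\gamma\le\delta(X)\le\delta(T)\le\sum_{e\in T}\omega(e)\delta(e)\le\omega(X)\le(1+3/J)(\beta+J^{-2}).
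\]
This contradicts \eqref{eq:gamma} and proves part 1.

For part 2, return to a finite matroid with $g_w=2$, and put $\eps=1/30$. Run the deletion process for time $(1+\eps)\ln m$. By part 1, for each fixed $x\ge2$, the expected number of surviving circuits with weight in $[x,x+\eps]$ is at most
\[
m^{x+\eps+o(1)-(1+\eps)x}=o(1).
\]
So the expected number of surviving circuits of weight at most $K_1/\eps$ is $o(1)$. Deleting one element from each of them lowers the nullity by at most their number, and leaves girth at least $K_1/\eps$. Apply Lemma~\ref{lem:delete} to what remains, for a further time $\eps\ln m$. This shows that $\E\,\nu(S_{(1+2\eps)\ln m})\le1$ for $m\ge m_0(\MM)$. By Lemma~\ref{lem:sam},
\[
\sum_{C\ne\varnothing}m^{-2\ln2\,(1+2\eps)\,w(C)}\le1.
\]
Since $4\ln2\,(1+2\eps)<3$, at most $m^{3\alpha}$ nonempty cycles have weight at most $2\alpha$.
\end{proof}

\section{Application to Computing the Girth}\label{sec:alg}

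The algorithm needs only Section~\ref{sec:linear}. It is the random deletion algorithm of \cite{CCZ}, followed by exhaustive search of the kernel.

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
We may assume that $m\ge2$ and that the matroid has a circuit. Let $g$ be its girth, and put $K=c_qK_1$ and $\eta=m^{-2K\alpha}$. For each guess $h\in[m]$, choose a dyadic rational $\lambda\in[m^{-2K/h},m^{-K/h}]$ with $O(\log m)$ bits. A trial keeps each element independently with probability $\lambda$, and computes the kernel of the set $S$ of kept columns. If the kernel has at most $2q/\eta$ vectors, the trial lists them and records the supports that are circuits.

Suppose $h=g$. A given $\alpha$-minimum circuit lies in $S$ with probability at least $\eta$. Lemmas~\ref{lem:delete} and~\ref{lem:sam} give $\E\,q^{\nu(S)}\le q$, so the kernel is too large with probability at most $\eta/2$. The trial therefore records the circuit with probability at least $\eta/2$. There are at most $2^m$ circuits, so $\lceil4m/\eta\rceil$ trials record all $\alpha$-minimum circuits with probability at least $1-e^{-m}$. Run this many trials for every $h$, and output the recorded circuits whose size is at most $\alpha$ times the smallest size recorded.
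\end{proof}

\end{document}
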